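\documentclass[10pt, conference, compsocconf]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\occ}{\mathrm{occ}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\rext}{\mathrm{right}}
\newcommand{\lext}{\mathrm{left}}
\newcommand{\E}{\mathcal{E}}

\begin{document}

\title{Low-Expansion Encodings of Edit Distance\\
\large and Compression that is Stable under Edits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give the first efficiently decodable encoding of edit distance into a Hamming cube of polynomial dimension whose expansion is sublogarithmic. Strings of length at most $n$ are mapped to $n^{O(1)}$ bits, and every insertion, deletion, substitution or block move changes at most $(\log\log n)^{O(1)}$ of them. The encoding uses a random seed of $O(\log n)$ bits. The bound on the expansion holds for every seed, and each string is recovered from its encoding in polynomial time with high probability.

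This answers the randomized version of a question of Jowhari (Problem~59 on the list of open problems in sublinear algorithms), who asked for expansion $o(\log n)$. It is an exponential improvement over the expansion $O(\log n\log^* n)$ obtained from locally consistent parsing.

The encoding also compresses. A string with $z$ Lempel--Ziv phrases is represented by a canonical set of $z\log^{1+o(1)} n$ machine words, of which an edit replaces only $(\log\log n)^{O(1)}$.
\end{abstract}

\section{Introduction}

We show how to write any string of length at most $n$ as a vector of $n^{O(1)}$ bits, so that the string can be read back in polynomial time and a single edit flips only $(\log\log n)^{O(1)}$ bits. The same holds for moving a substring of any length to a new place. The vector is sparse whenever the string is compressible.

When a string is stored as an array, one insertion can change almost every cell. A linked list avoids this, but its layout depends on the history of the string. Two parties that hold similar strings and have never communicated will not hold similar lists. One would like a representation $f(x)$ that depends on the string $x$ alone, determines $x$, and changes little when $x$ is edited. We say that $f$ has \emph{expansion} $C$ if the Hamming distance between $f(x)$ and $f(y)$ is always at most $C$ times the edit distance\footnote{That is, the least number of insertions, deletions and substitutions of single letters needed to turn $x$ into $y$.} between $x$ and $y$. Such a map turns edits into bit flips, to which syndromes, linear sketches and set reconciliation can then be applied. It is also a history-independent~\cite{NT} way of storing a string with few writes per update. The dimension must be restricted, since otherwise one can give each string its own coordinate.

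Jowhari~\cite{Jow} introduced these encodings to design communication protocols for edit distance. For strings without repeated letters he obtained constant expansion in quadratic dimension. For general strings he gave a randomized encoding with polynomial dimension and expansion $O(\log n\log^* n)$. In 2014 he asked whether expansion $o(\log n)$ is possible in polynomial dimension, preferably with polynomial-time encoding and decoding~\cite{P59}. The question was posed both for deterministic and for randomized maps. This paper concerns randomized maps. We require that $x$ can be decoded from $f(x)$ with high probability.\footnote{Asking only that each fixed pair of strings be separated with high probability would be too weak. The indicator vector of a hash value achieves that with expansion $2$.}

In practice, files are cut at content-defined boundaries and the pieces are named by their hashes~\cite{LBFS}. The list of names is again a string, so one repeats the process and obtains a tree. The rigorous form of this idea is locally consistent parsing~\cite{SV,MSU,CPSV,CM}, on which Jowhari's encoding is based. An edit changes $O(\log^* n)$ nodes on each of the $O(\log n)$ levels of the parse tree. Randomized parsings remove the factor $\log^* n$ with high probability~\cite{GKKLS}. They do not remove the factor $\log n$, because every ancestor of the edited letter gets a new name.

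Other work has relaxed or changed the requirements. The embedding of Chakraborty, Goldenberg and Kouck\'y~\cite{CGK} maps strings at edit distance $k$ to Hamming distance at most $ak^2$ with probability $1-O(a^{-1/2})$. This guarantee is quadratic in $k$ and has a heavy tail, so it gives no comparable bound on the expansion, even in expectation. For embeddings that must also keep distant strings apart, the distortion is at least logarithmic~\cite{KRa} and is now known to be $\exp(\Theta(\sqrt{\log n\log\log n}))$~\cite{OR,OAI}. Document exchange, which was Jowhari's original application, has since been handled by more direct methods, see for example~\cite{BZ,CJLW}. Those protocols send a summary that determines $x$ only together with a nearby string, and they do not yield an encoding. To our knowledge no encoding with expansion $o(\log n)$ was known.

\section{Our Results}

We answer Jowhari's question for randomized maps in the affirmative, with efficient encoding and decoding. An \emph{operation} is the insertion, deletion or substitution of a letter, or a \emph{block move}, which turns $ABCD$ into $ACBD$ for arbitrary strings $A,B,C,D$.

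\begin{theorem}\label{thm:main}
Let $c\ge1$ be a constant, let $n$ be sufficiently large, and let $\Sigma$ be an alphabet with at most $n$ letters. There are maps $f_r:\Sigma^{\le n}\to\{0,1\}^{m}$ with $m=n^{O(c)}$, indexed by a seed $r$ of $O(c\log n)$ bits and computable in polynomial time, with the following properties.
\begin{enumerate}
\item For every seed $r$ and all $x,y\in\Sigma^{\le n}$ that differ by one operation, $f_r(x)$ and $f_r(y)$ differ in
\[O\big((\log\log n)^4(\log^* n)^2\big)\]
coordinates.
\item There is a deterministic polynomial-time algorithm which, for every $x$, computes $x$ from $r$ and $f_r(x)$ with probability at least $1-n^{-c}$ over $r$.
\end{enumerate}
\end{theorem}

By the triangle inequality, $k$ operations change $k(\log\log n)^{O(1)}$ coordinates. As in~\cite{Jow}, the seed serves only to give short names to long words. Since the first property holds for every seed, the operations may be chosen by an adversary who knows the seed.

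The polynomial dimension need not be paid for in storage, because one can list the nonzero coordinates instead. For repetitive strings this list is short.

\begin{theorem}\label{thm:sparse}
If the LZ77 parse of a nonempty string $x$ has $z$ phrases, then for every seed the vector $f_r(x)$ has $O(z\log n\,(\log\log n)^2\log^* n)$ nonzero coordinates.
\end{theorem}

Both theorems rest on a combinatorial statement, Theorem~\ref{thm:words}. It provides a fixed set of words from which every string can be assembled in $O(\log\log n)$ steps, even though any position of any string lies in only $O(\log\log n\log^* n)$ mutually non-nested occurrences of these words.

\section{Standard Words and the Structure of the Encoding}

This section defines $f_r$. Section~\ref{sec:intuition} explains the idea, Section~\ref{sec:notation} fixes notation, Section~\ref{sec:standard} states what we need from standard words, and Section~\ref{sec:encoding} gives the construction.

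\subsection{Intuition for the Encoding}\label{sec:intuition}

A string without repeated letters is determined by its set of adjacent pairs, and an edit changes only a constant number of pairs. No hierarchy is needed, because each letter has only one continuation. The same principle underlies the reconstruction of a string from its short substrings~\cite{Ukk}, which has recently been used to construct deletion codes~\cite{EG}. It fails for strings with long repeats.

We recover unique continuation by counting. If a word occurs fewer than $2\theta$ times, then at most one of its one-letter extensions to the right occurs $\theta$ times. So consider only the words that occur at least $\theta$ times. Among them, the minimal words that occur fewer than $2\theta$ times behave like distinct letters. We call them \emph{tags}. They generalize minimal unique substrings~\cite{IS}. The text between two consecutive tags is made of words that occur at least $2\theta$ times. If the decoder already knows those words, then it suffices to record the link from each tag to the next. In this way the decoder can pass from threshold $2\theta$ to threshold $\theta$, and eventually to $\theta=1$.

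Two difficulties remain. First, one position can lie in very many minimal words, so one edit can destroy many tags. We therefore count only the words in a special set, which we call \emph{standard}. This set is thin enough that few tags overlap at any position, and rich enough that each link has a short description.

Second, there are $\log n$ dyadic thresholds, and an edit may affect all of them. We use tags only for $\theta$ up to a polylogarithmic value. More frequent words are described directly by shorter ones, as in a parse tree, but with a frequency threshold that grows with the length of the word. Along a nested sequence of words the counts fall while the thresholds rise. Hence an edit can push words of only one length scale in the sequence across their threshold.

\subsection{String Notation}\label{sec:notation}

Logarithms are to base two. The positions of a string $z$ are $0,\dots,|z|-1$ and its \emph{boundaries} are $0,\dots,|z|$. We write $z[a,e)$ for the substring at positions $a,\dots,e-1$. An \emph{occurrence} of a word $U$ in $z$ is an interval $[a,e)$ with $z[a,e)=U$. A set of intervals is an \emph{antichain} if none of them contains another. The \emph{interior} of a word is obtained by deleting its first and last letters. The \emph{rank} of a nonempty word $U$ is $\rk(U)=\lfloor\log|U|\rfloor+1$. An integer $q\ge1$ is a \emph{period} of $z$ if $z[i]=z[i+q]$ whenever both are defined.

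A \emph{text} $T$ is a multiset of strings of total length at most $n$. The number of occurrences of $U$ in its members, overlapping or not, is $\occ_T(U)$. A word is \emph{$\theta$-frequent} if $\occ_T(U)\ge\theta$. Nonempty substrings of a $\theta$-frequent word are $\theta$-frequent. We identify a string $x$ with the text $\{x\}$.

\subsection{Standard Words and Recipes}\label{sec:standard}

Suppose that some nonempty words have been designated as standard. A \emph{recipe} for a string $z$ is a sequence of instructions that fills an empty array of length $|z|$ with $z$. Each instruction does one of the following.
\begin{itemize}
\item It writes a given letter at a given position.
\item It writes a given standard word at a given position.
\item For a given $q$, it fills a given interval from left to right by the rule $z[i]\gets z[i-q]$, or from right to left by the rule $z[i]\gets z[i+q]$.
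\end{itemize}
Instructions may overlap. They must write only correct letters and read only filled cells. In particular, every standard word in a recipe for $z$ is a substring of $z$.

\begin{theorem}\label{thm:words}
There are an integer $w=O(\log\log n\log^* n)$ and a set of standard words, depending only on $n$ and $\Sigma$ and decidable in polynomial time, such that the following hold for every $z\in\Sigma^{\le n}$.
\begin{enumerate}
\item \emph{(Thinness)} An antichain of occurrences of standard words in $z$ that all contain a common position has at most $w$ members.
\item \emph{(Covering)} The string $z$ has a recipe with $O(\log\log n)$ instructions, which can be computed in deterministic polynomial time.
\end{enumerate}
\end{theorem}

We prove this in Section~\ref{sec:construction}. Until then we use only these two properties.

\subsection{Entries, Records and the Map $f_r$}\label{sec:encoding}

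We associate with a text $T$ a set $\E(T)$ of \emph{entries}. An entry consists of a short label and a word occurring in $T$. There are two kinds.

\paragraph{Popular words}
A standard word $U$ is \emph{popular} if $\occ_T(U)\ge w\cdot\rk(U)$. Standard substrings of a popular word are popular. A popular word is \emph{maximal} if it is not a proper substring of a popular word of the same rank. Each maximal popular word $U$ gives the entry $(\mathsf{popular},U)$.

Let $K$ be the least power of two with $K\ge w(\log n+1)$. Then every $K$-frequent standard word is popular, and $\log K=O(\log\log n)$.

\paragraph{Extensions of tags}
Let $\theta\in\{1,2,4,\dots,K/2\}$.

\begin{definition}
A \emph{$\theta$-tag} of $T$ is a standard word $t$ such that $\theta\le\occ_T(t)<2\theta$ and all proper standard substrings of $t$ are $2\theta$-frequent.
\end{definition}

We omit $\theta$ when it is fixed. Three facts will be used repeatedly.
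\begin{enumerate}
\item[(F1)] No tag is a proper substring of another. So the occurrences of tags in any string form an antichain, and their left ends and right ends appear in the same order.
\item[(F2)] A standard word $U$ with $\theta\le\occ_T(U)<2\theta$ contains a tag, namely any shortest standard substring of $U$ that is not $2\theta$-frequent.
\item[(F3)] If $\occ_T(V)<2\theta$, then of any two $\theta$-frequent words with prefix $V$, one is a prefix of the other. Otherwise their occurrences would begin at $2\theta$ distinct occurrences of $V$. The same holds for suffixes.
\end{enumerate}

The \emph{right extension} $\rext_T(t)$ of a tag $t$ is produced as follows. Start with $Z=t$. While $Z$ contains only one occurrence of a tag and there is a letter $\sigma$ such that $Z\sigma$ is $\theta$-frequent, replace $Z$ by $Z\sigma$. The letter is unique by (F3). The result is $\theta$-frequent. Apart from its prefix $t$ it contains at most one occurrence of a tag, and that occurrence is a suffix. The \emph{left extension} $\lext_T(t)$ is defined symmetrically. Each $\theta$-tag $t$ gives the two entries
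\[
\big((\theta,\rightarrow,|t|),\ \rext_T(t)\big),\qquad
\big((\theta,\leftarrow,|t|),\ \lext_T(t)\big).
\]
This completes the definition of $\E(T)$.

\paragraph{From entries to bits}
The \emph{description} of a word $Z$ is the following recipe. Write its first and last letters. Split its interior into two halves whose lengths differ by at most one, and apply Theorem~\ref{thm:words} to each half. The description depends only on $Z$ and has $O(\log\log n)$ instructions. Each standard word in it lies in the interior of $Z$. Such a word has length at most $|Z|/2$ and therefore has smaller rank than $Z$.

We name words by Karp--Rabin fingerprints~\cite{KR}. Identify $\Sigma$ with a subset of $\{0,\dots,n-1\}$ and fix a prime $P\in[n^{c+10},2n^{c+10}]$. For a uniformly random seed $r\in\mathbb{Z}_P$, the \emph{name} of $U$ is
\[h_r(U)=\Big(|U|,\ \sum\nolimits_i U[i]\,r^i \bmod P\Big).\]
An entry $(\ell,Z)$ has one \emph{record} $(\ell,h_r(Z),i,I)$ for each instruction of the description of $Z$. Here $i$ is the index of the instruction, and $I$ is the instruction with its standard word, if any, replaced by its name. A record has $O(c\log n)$ bits, so there are $m=n^{O(c)}$ possible records.

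Finally, $f_r(x)\in\{0,1\}^m$ is the indicator vector of the set of all records of the entries in
\[\E(x)\cup\{(\mathsf{whole},x)\}.\]
It can be computed in polynomial time by examining all substrings of $x$.

\section{Decoding and Expansion}

We first give the decoder and prove it correct. We then bound the effect of an operation on the entries, and deduce Theorems~\ref{thm:main} and~\ref{thm:sparse}.

\subsection{Algorithm 1: Recovery by Decreasing Frequency}

The decoder maintains a list of strings. We call a word \emph{known} if it is a substring of a string on the list. To \emph{recover} an entry, the decoder collects the records with its label and name, looks up each name in their instructions among the known words, and executes the instructions. If a lookup fails or is ambiguous, it aborts.

Suppose all entries for a threshold $\theta$ have been recovered. Their labels then identify all $\theta$-tags and their extensions. The \emph{chain} of a tag $t$ is the following string. Begin with $\lext_x(t)$ and set $u=t$. Append $\rext_x(u)$ without its prefix $u$. If $\rext_x(u)$ ends with a second tag and fewer than $n$ letters have been appended in total, let $u$ be that tag and repeat the appending step. A chain has length at most $3n$. It need not be a substring of $x$.

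\begin{algorithm}[htb]
\caption{Decoding $x$ from $f_r(x)$}
\begin{algorithmic}[1]
\For{$k=1,\dots,\lfloor\log n\rfloor+1$}
  \State recover the $\mathsf{popular}$ entries of rank $k$
  \State add their words to the list
\EndFor
\For{$\theta=K/2,K/4,\dots,1$}
  \State recover the extensions of all $\theta$-tags
  \State add the chain of every $\theta$-tag to the list
\EndFor
\State recover the $\mathsf{whole}$ entry and output its word
\end{algorithmic}
\end{algorithm}

If there are no records at all, the decoder outputs the empty string.

\subsection{Correctness of Algorithm 1}

\begin{lemma}\label{lem:chain}
Every standard word $U$ with $\theta\le\occ_x(U)<2\theta$ is a substring of the chain of a $\theta$-tag.
\end{lemma}
\begin{proof}
By (F2), $U$ contains a tag. Let $t_1,\dots,t_k$ be the occurrences of tags in $U$, ordered as in (F1). All nonempty substrings of $U$ are $\theta$-frequent, so by (F3) the processes that define the extensions of the $t_i$ follow the letters of $U$. Thus the prefix of $U$ that ends with $t_1$ is a suffix of $\lext_x(t_1)$. For $i<k$, the part of $U$ from the start of $t_i$ to the end of $t_{i+1}$ equals $\rext_x(t_i)$. The suffix of $U$ that starts with $t_k$ is a prefix of $\rext_x(t_k)$. Since $|U|\le n$, the chain of $t_1$ contains $U$.
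\end{proof}

Let $\mathcal{S}(x)$ be the set of all substrings of $x$ and of the chains of its tags, over all thresholds. This set does not depend on the seed.

\begin{lemma}\label{lem:decode}
If $h_r$ is injective on $\mathcal{S}(x)$, then Algorithm~1 outputs $x$ in polynomial time.
\end{lemma}
\begin{proof}
The word of every entry occurs in $x$, so the records are grouped into entries correctly. As long as no error has been made, all known words lie in $\mathcal{S}(x)$. An entry is then recovered correctly provided the standard words in its description are known. We check this for each step.

In the first loop we claim that after round $k$ all popular words of rank at most $k$ are known. The description of a popular word of rank $k$ uses only popular words of smaller rank. So by induction all maximal popular words of rank $k$ are recovered, and every popular word of rank $k$ is a substring of one of them. After this loop all $K$-frequent standard words are known.

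In the second loop, assume that all $2\theta$-frequent standard words are known at the start of round $\theta$. An extension of a $\theta$-tag is $\theta$-frequent and has no tag in its interior. By (F2), every standard word in its interior is $2\theta$-frequent and hence known. So all extensions are recovered. By Lemma~\ref{lem:chain}, all $\theta$-frequent standard words are known at the end of the round.

After round $\theta=1$ every standard substring of $x$ is known, so $x$ is recovered. The list has polynomial total length throughout, which gives the running time.
\end{proof}

\subsection{The Effect of a Break}

A \emph{break} replaces one member $u\sigma v$ of a text $T$ by the two strings $u$ and $v$, where $\sigma$ is a letter or is empty. Let $T'$ be the resulting text. We write $\occ$ and $\occ'$ for the counts in $T$ and $T'$. An occurrence in $u\sigma v$ is \emph{destroyed} if it lies neither within $u$ nor within $v$. Then $\occ(U)-\occ'(U)$ is the number of destroyed occurrences of $U$.

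Every destroyed occurrence contains the position $p=|u|$. So by thinness an antichain of destroyed occurrences of standard words has at most $w$ members. Distinct occurrences of one word form an antichain, so for every standard word $U$,
\begin{equation}\label{eq:drop}
\occ(U)-w\le\occ'(U)\le\occ(U).
\end{equation}

\begin{lemma}\label{lem:popular}
The sets of maximal popular words of $T$ and $T'$ differ in at most $w+w^2$ words.
\end{lemma}
\begin{proof}
A word that is popular in $T'$ is popular in $T$. Hence a maximal popular word of $T$ that remains popular also remains maximal. Call the other maximal popular words of $T$ \emph{lost}.

No lost word $U$ is a proper substring of a lost word $V$. Indeed, maximality would give $\rk(U)<\rk(V)$, and then by \eqref{eq:drop},
\[\occ'(U)\ge\occ(V)-w\ge w\cdot\rk(V)-w\ge w\cdot\rk(U),\]
so $U$ would remain popular. Each lost word has a destroyed occurrence. Choosing one for each gives an antichain, so at most $w$ words are lost.

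Now let $U$ be maximal popular in $T'$ but not in $T$. It is a proper substring of a maximal popular word $V$ of $T$ of the same rank, and $V$ must be lost. Since $|U|>|V|/2$, any occurrence of $U$ in $V$ contains position $\lfloor|V|/2\rfloor$. For fixed $V$, none of these words $U$ is a substring of another. By thinness there are at most $w$ of them.
\end{proof}

Fix $\theta$, and let $A$ and $A'$ be the sets of $\theta$-tags of $T$ and $T'$.

\begin{lemma}\label{lem:tags}
$|A\triangle A'|\le 2w+2w^2$.
\end{lemma}
\begin{proof}
Let $t\in A'\setminus A$. Counts in $T$ are at least as large as in $T'$, so $t$ can fail to be a tag of $T$ only because $\occ(t)\ge2\theta$. Thus $t$ has a destroyed occurrence. By (F1) and thinness, $|A'\setminus A|\le w$. In the same way, at most $w$ words $t\in A$ have $\occ'(t)<\theta$.

Every remaining $t\in A\setminus A'$ satisfies $\theta\le\occ'(t)<2\theta$. By (F2) it properly contains some $t'\in A'$, and $t'\notin A$ by (F1). Fix $t'$ and suppose that $k$ of the remaining words contain it. Together they have at least $k\theta$ occurrences in $T'$, and each of these contains an occurrence of $t'$. There are fewer than $2\theta$ occurrences of $t'$ in $T'$. By (F1) and thinness, each lies in at most $w$ occurrences of words from $A$. Therefore $k\theta<2\theta w$. Summing over the at most $w$ choices of $t'$ gives the bound.
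\end{proof}

\begin{lemma}\label{lem:extensions}
At most $|A\triangle A'|+w+1$ tags $t\in A\cap A'$ satisfy $\rext_T(t)\ne\rext_{T'}(t)$. The same holds for left extensions.
\end{lemma}
\begin{proof}
Run the two extension processes for such a tag $t$ side by side. A letter that can be appended in $T'$ can also be appended in $T$, so by (F3) they agree while both are running. Let $Z_t$ be the word at which exactly one of them stops. Then $\occ'(Z_t)\ge\theta$. Since $t$ is a tag of both texts, it properly contains no word from $A\cup A'$. Since neither process stopped earlier, any occurrence in $Z_t$ of a word from $A\cup A'$, other than the prefix $t$, is a suffix. There are two cases.

\emph{Case 1: a process stops because $Z_t$ ends with a second tag $t'$.} The other process continues, so $t'\in A\triangle A'$, and in particular $\occ'(t')<2\theta$. We claim that $t'$ determines $t$. Suppose that $s\in A\cap A'$ also falls under this case with the same $t'$. By (F3) for $T'$ we may assume that $Z_s$ is a suffix of $Z_t$. The tag $s$ is a proper prefix of $Z_s$, so it has an occurrence in $Z_t$ that is not a suffix. This occurrence must be the prefix $t$. Hence $s=t$, and this case accounts for at most $|A\triangle A'|$ tags.

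\emph{Case 2: a process stops because no letter can be appended.} This must be the process for $T'$, so $\occ(Z_t\alpha)\ge\theta>\occ'(Z_t\alpha)$ for some letter $\alpha$. Take a destroyed occurrence of $Z_t\alpha$. It contains $p$ and begins with an occurrence of $t$. By (F1) and thinness, at most $w$ tags of $T$ have an occurrence containing $p$. Suppose instead that this occurrence of $t$ lies entirely before $p$. Then it is the last occurrence of a tag of $T$ that lies entirely before $p$. A later one would lie within $Z_t$ and would have stopped the process for $T$. So this case accounts for at most $w+1$ tags.

For left extensions, argue symmetrically with $p=|u\sigma|-1$, which also lies in every destroyed occurrence.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:sparse}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:popular}, \ref{lem:tags} and~\ref{lem:extensions}, a break changes $\E(T)$ in $O(w^2\log K)$ entries. If $x$ and $y$ differ by an insertion, deletion or substitution, then one break takes each of them to the same text $\{u,v\}$. If they differ by a block move, then three breaks take each of them to the same text $\{A,B,C,D\}$. In both cases $|\E(x)\triangle\E(y)|=O(w^2\log K)$. For a fixed seed, the $O(\log\log n)$ records of an entry depend on that entry alone. Including the two $\mathsf{whole}$ entries, $f_r(x)$ and $f_r(y)$ therefore differ in
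\[O(w^2\log K\log\log n)=O\big((\log\log n)^4(\log^* n)^2\big)\]
coordinates.

For decoding, (F1) shows that there are at most $n$ tags per threshold. Each chain has $O(n^2)$ substrings, so $|\mathcal{S}(x)|=O(n^4)$. Two distinct words of length at most $3n$ get the same name with probability at most $3n/P$. Hence $h_r$ fails to be injective on $\mathcal{S}(x)$ with probability $O(n^9/P)\le n^{-c}$. Lemma~\ref{lem:decode} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
We use the fact that phrase ends form a string attractor~\cite{KP}: the leftmost occurrence of any nonempty substring of $x$ contains the last position of a phrase, since otherwise it would be a copy of an earlier occurrence. By thinness, a set of standard substrings of $x$ in which no word is a substring of another has at most $wz$ members. This applies to the maximal popular words of each rank and to the tags for each threshold. So there are $O(wz\log n)$ entries, each with $O(\log\log n)$ records.
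\end{proof}

\section{Constructing Standard Words and the Proof of Theorem~\ref{thm:words}}\label{sec:construction}

A standard word will consist of a \emph{marker}, which fixes its position in a way that depends only on the content, and two margins. Words of larger scale are to end on coarser grids. We also shift each end slightly, so that no word of much smaller scale can end just beyond it. This is what forces words of different scales to be nested.

Let $L=\lfloor\log n\rfloor$. The \emph{levels} are $1,\dots,L$.

\subsection{Markers}

The next lemma is a variant of known tools, including Krieger's marker lemma~\cite{Kri}, string synchronizing sets~\cite{KK} and partitioning sets~\cite{BGP}. We prove the form we need, using two classical results.

The first is due to Cole and Vishkin~\cite{CV}. Consider a disjoint union of directed paths whose vertices carry $B$-bit labels, with distinct labels on adjacent vertices. There is a deterministic polynomial-time rule, depending only on $B$, that selects a maximal independent set. Whether a vertex is selected depends only on the labelled subpath within $O(\log^* B)$ steps of it.

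The second is the theorem of Fine and Wilf~\cite{FW}: a string with periods $q$ and $q'$ and length at least $q+q'$ has period $\gcd(q,q')$. It implies the following \emph{gluing property}. If two intervals of a string have periods $q$ and $q'$ and share at least $q+q'$ positions, then their union has period $\gcd(q,q')$. Indeed, the overlap has this period and contains a full period of each interval.

\begin{lemma}\label{lem:markers}
There is a power of two $\kappa\ge8$ with $\kappa=O(\log^* n)$ such that, for each level $j$, there is a set of words called \emph{$j$-markers} with the following properties. Here $\tau=2^j$.
\begin{enumerate}
\item Each $j$-marker has length in $(3\tau,\kappa\tau]$, and $j$-markers can be recognized in polynomial time.
\item In any string, at most $3(\ell/\tau+1)$ occurrences of $j$-markers start in any range of $\ell$ consecutive boundaries. The same bound holds for their ends.
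\item A string of length at least $\kappa\tau$ that contains no $j$-marker has a period of at most $\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a string $z$ and $0\le i\le|z|-3\tau$, the \emph{window} at $i$ is $z[i,i+3\tau)$. Call it \emph{periodic} if it has a period of at most $\tau$. Two equal windows at distinct positions at distance at most $\tau$ are periodic.

Let $Q_0$ be the set of positions whose window is not periodic. We construct $Q_0\supseteq Q_1\supseteq\dots\supseteq Q_j$ so that distinct members of $Q_k$ are at distance at least $2^k$. Given $Q_k$ with $k<j$, join two members if their distance is less than $2^{k+1}$. Only consecutive members can be joined, so this is a union of paths. Label each vertex by its window. Adjacent labels differ, and we let $Q_{k+1}$ be the maximal independent set given by the Cole--Vishkin rule.

By maximality, every member of $Q_0$ is within distance $\sum_{k<j}2^{k+1}<2\tau$ of $Q_j$. Round $k$ looks a distance $O(2^k\log^* n)$ in each direction. So there is an integer $\kappa'\ge2$ with $\kappa'=O(\log^* n)$, independent of $j$, with the following property for $\rho=\kappa'\tau$. Whenever $[i-\rho,i+\rho)$ lies within $z$, the word $z[i-\rho,i+\rho)$ determines whether $i\in Q_j$. Let $\kappa$ be the least power of two with $\kappa\ge2\kappa'+6$.

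There are three types of markers. Those of the first type are the words of length $2\rho$ whose position $\rho$ belongs to $Q_j$. Those of the second type are the words of length $3\tau+1$ whose first window is periodic and whose second is not. Those of the third type are the words of length $3\tau+1$ whose second window is periodic and whose first is not. Property~1 is immediate.

For property~2 it suffices to show that occurrences of the same type are at distance at least $\tau$. For the first type this holds by construction. Suppose markers of the second type start at $i<i'\le i+\tau$. The periodic windows at $i$ and $i'$ share at least $2\tau$ positions, so by gluing their union has a period of at most $\tau$. This union contains the window at $i+1$, a contradiction. The third type is symmetric.

For property~3, a string without markers of the last two types has either only periodic windows or none. If it has none, then some member of $Q_j$ is within distance $2\tau$ of position $\rho+2\tau$. This gives a marker of the first type within $[0,2\rho+4\tau)$. So all windows are periodic, and gluing them one after another gives the claim.
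\end{proof}

\subsection{Stops and Standard Words}

For a level $j$, let $j^*$ be obtained by clearing the lowest nonzero bit in the binary expansion of $j$, as in a Fenwick tree~\cite{Fen}. Iterating $j\mapsto j^*$ reaches $0$ in at most $\log L+1$ steps. Moreover, any integer lies in at most $\log L+1$ of the intervals $[j^*,j)$, because those with the same lowest nonzero bit of $j$ are disjoint.

Let $\beta$ be the least power of two with $\beta>144\kappa L$, and set
\[\lambda_j=4\kappa2^j,\qquad g_j=2^{j^*},\qquad \delta_j=\lceil g_j/\beta\rceil .\]
At level $j$, these will be the maximum length of a word, the spacing of the grid for its ends, and the tolerance for shifting an end. Note that $\delta_j\le g_j\le2^{j-1}$. Write $i\prec j$ if $\lambda_i\le g_j/\beta$. Equivalently, $i+\Delta\le j^*$, where $\Delta=\log(4\kappa\beta)=O(\log\log n)$. This relation is a strict partial order.

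Fix a string $z$. An occurrence $[s,s')$ of an $i$-marker \emph{blocks} the boundary $e$ if
\[s'\le e\le s'+\lambda_i\quad\text{and}\quad |e-s'-ag_i|<\delta_i\]
for some integer $a$. A boundary is \emph{$j$-safe} if it is not blocked by any occurrence of an $i$-marker with $i\prec j$ and $g_i\ge\beta$. This depends only on the $g_j$ letters before the boundary, since a blocking marker lies within the last $2\lambda_i\le g_j$ of them.

For an occurrence $[s,s')$ of a $j$-marker and an integer $a\ge1$, its $a$-th \emph{right stop} is the least $j$-safe boundary $e\ge s'+ag_j$, if there is one. Whether $e$ is this stop depends only on $z[s',e)$. \emph{Left stops} are defined by the mirror image of these definitions. The arguments below use only Lemma~\ref{lem:markers}, which is symmetric, so they apply to both sides.

\begin{lemma}\label{lem:safe}
Among any $\delta_j$ consecutive boundaries of $z$, at least one is $j$-safe. Hence the $a$-th right stop of $[s,s')$ exists if $s'+(a+1)g_j\le|z|$. Whenever it exists, it lies in $[s'+ag_j,\ s'+ag_j+\delta_j)$.
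\end{lemma}
\begin{proof}
Fix $i\prec j$ with $g_i\ge\beta$. Then $\lambda_i\le\delta_j$ and $\delta_i=g_i/\beta$. The $i$-markers that block one of the given boundaries end in a range of at most $2\delta_j$ boundaries. There are at most $3(2\delta_j/2^i+1)\le9\delta_j/2^i$ of them. Each blocks at most $2\delta_i(\lambda_i/g_i+1)\le16\kappa2^i/\beta$ boundaries. Summing over $i$, at most $144\kappa L\delta_j/\beta<\delta_j$ of the given boundaries are blocked.
\end{proof}

\begin{definition}
A word $U$ is \emph{standard of level $j$} if $|U|\le\lambda_j$ and $U$ contains an occurrence of a $j$-marker for which $0$ is a left stop, $|U|$ is a right stop, and at least one of these two is the first stop on its side. A word is \emph{standard} if it is standard of some level.
\end{definition}

This can be tested in polynomial time. Stops depend only on the letters between the marker and the stop. So an interval of any string $z$ is an occurrence of a standard word exactly when it satisfies the definition with stops computed in $z$.

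\subsection{Thinness}

\begin{proof}[Proof of Theorem~\ref{thm:words}, part 1]
Fix an antichain of occurrences of standard words in $z$ that all contain the position $p$. For each member fix a level and a marker as in the definition.

\emph{Each level has $O(\kappa)$ members.} The marker of a member of level $j$ starts within distance $\lambda_j$ of $p$. By Lemma~\ref{lem:markers} there are $O(\kappa)$ such markers. For a given marker, the intervals that begin at its first left stop are nested, and so are those that end at its first right stop. So each marker belongs to at most two members.

\emph{The levels can be partitioned into $O(\log\log n)$ sets that are totally ordered by $\prec$.} Associate with level $j$ the interval $[j^*,j+\Delta)$. Two levels are comparable exactly when their intervals are disjoint. An integer lies in at most $\log L+1$ of the intervals $[j^*,j)$ and in at most $\Delta$ of the intervals $[j,j+\Delta)$. Colouring the associated intervals greedily from left to right therefore uses at most $\Delta+\log L+1$ colours, and each colour class is totally ordered.

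\emph{In each such set, at most four levels have members.} Let $U_1,\dots,U_k$ be members with levels $j_1\prec\dots\prec j_k$. For $a<b$ the interval $U_a$ is not contained in $U_b$, so it \emph{protrudes} from $U_b$ on the left or on the right. We claim that there are no $a<b<d$ such that $U_a$ protrudes from $U_b$ and $U_b$ protrudes from $U_d$ on the same side.

By symmetry consider the right side, and let $e_a>e_b>e_d>p$ be the right ends of the three intervals. Put $i=j_b$. Since $j_a\prec i$, we have $g_i\ge\beta$ and $|U_a|\le\delta_i$. Let $[s,s')$ be the marker of $U_b$. By Lemma~\ref{lem:safe} there is an integer $\nu\ge1$ with
\[s'+\nu g_i\le e_b<s'+\nu g_i+\delta_i .\]
If $s'>e_d$, then $e_b>e_d+g_i\ge e_d+\delta_i$. Otherwise $s'\le e_d<e_b\le s'+\lambda_i$. The boundary $e_d$ is $j_d$-safe, so it is not blocked by $[s,s')$, and hence $|e_d-s'-\nu g_i|\ge\delta_i$. Since $e_d<e_b$, this forces $e_d\le s'+\nu g_i-\delta_i$. In both cases $e_b\ge e_d+\delta_i$. But then
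\[e_a\le p+|U_a|<e_d+\delta_i\le e_b,\]
which is a contradiction and proves the claim.

Label each index $b$ by the set of sides on which some $U_a$ with $a<b$ protrudes from $U_b$. If $b<d$, then $U_b$ protrudes from $U_d$ on some side. That side belongs to the label of $d$, and by the claim it does not belong to the label of $b$. So the labels are distinct subsets of a set of size two, and $k\le4$.

Multiplying the three bounds shows that the antichain has $O(\kappa\log\log n)$ members.
\end{proof}

\subsection{Covering}

We fill the middle of the string first and then work towards its ends. The next lemma gives one step on the right. Its mirror image gives one step on the left.

\begin{lemma}\label{lem:step}
Let $j$ be a level. Suppose an interval $[a,e)$ of $z$ has been filled, where $e-a\ge\kappa2^j$, $e\ge(\kappa+1)2^j$ and $|z|-e\le2^{j+1}$. Then at most one instruction extends the filled interval to a right end $e'$ with $|z|-e'\le2^{j^*+1}$.
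\end{lemma}
\begin{proof}
We may assume $e<|z|-2g_j$. Let
\[Y=z[e-\kappa2^j,\ |z|-2g_j).\]
If $Y$ contains no $j$-marker, then it has a period $q\le2^j$. Its first $\kappa2^j$ letters are filled, so one copy instruction fills the rest.

Otherwise let $[s,s')$ be an occurrence of a $j$-marker within $Y$. Its length exceeds $3\cdot2^j>|z|-e$, so $s<e$. Since $s\ge2^j\ge2g_j$, its first left stop exists and is at least $s-2g_j$. Let $\nu$ be the largest integer with $s'+(\nu+1)g_j\le|z|$. Then $\nu\ge1$, and the $\nu$-th right stop exists and exceeds $|z|-2g_j$. The word between these two stops has length at most $(\kappa+3)2^j\le\lambda_j$, so it is standard. We write it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:words}, part 2]
Call $z$ \emph{short} if $|z|<2(\kappa+4)$. A short string is written letter by letter with $O(\kappa)$ instructions. Otherwise let $J$ be the largest level with $(\kappa+4)2^J\le|z|$. Then $|z|<2(\kappa+4)2^J\le\lambda_J$. The \emph{core} of $z$ is the interval $[2^{J+1},|z|-2^{J+1})$, which has length at least $\kappa2^J$.

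Once the core is filled, Lemma~\ref{lem:step} applies on both sides with $j=J$. It then applies with $j=J^*$, and so on. After at most $\log L+1$ steps per side we reach $j=0$. At most two letters then remain on each side, and we write them directly. So it suffices to fill the core with $O(\kappa+\log L)=O(\log\log n)$ instructions.

Call $z$ \emph{marked} if its core contains a $J$-marker. Such a marker is at distance at least $2g_J$ from both ends of $z$. By Lemma~\ref{lem:safe} it has a first stop on each side, and on each side it has a stop within distance $2g_J$ of the end of $z$. Pair each of the latter stops with the first stop on the opposite side. This gives two standard words that together cover the core. Thus all short strings and all marked strings have recipes of the required length.

Suppose $z$ is neither short nor marked. By Lemma~\ref{lem:markers}, the least period $q$ of its core is at most $2^J$. Let $z'$ be the prefix of the core of length $3q$. We claim that $z'$ is short or marked. If not, let $J'$ be its level. The core of $z'$ then has a period $q'\le2^{J'}\le3q/(\kappa+4)<q$, and it has length at least $3q\kappa/(\kappa+4)\ge2q$. By gluing, $\gcd(q,q')$ is a period of the core of $z$. This contradicts the choice of $q$. So we can write $z'$ by the recipe already constructed and fill the rest of the core with one copy instruction.

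All choices above can be made deterministically in polynomial time, for instance by always taking the leftmost marker and the least period.
\end{proof}

This completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:sparse}. The entries of a string are defined without randomness, but their names are not, and we do not prove that any single seed gives a map that is injective on all of $\Sigma^{\le n}$. The deterministic version of Jowhari's question therefore remains open. We also do not know whether constant expansion is possible.

\end{document}
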